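\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Sym}{\mathbb{S}_0}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Bq}{\dot B^{-1}_{\infty,q}}

\begin{document}

\title[Small data beyond the Koch-Tataru theorem]{Small data and blow-up beyond the Koch-Tataru theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the unforced Navier-Stokes equation on $\R^3$ with smooth, compactly supported data which are arbitrarily small in $\dot B^{-1}_{\infty,q}$, $q>2$, and of norm at most $\sqrt3+\varepsilon$ in $BMO^{-1}$. We prove that the resulting solutions approximate every solution in $L^p$, $3<p<\infty$.

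If a backward discretely self-similar solution exists, as Alp\"oge and Buckmaster have announced, then some of these data blow up, at a prescribed time and place. Small data global regularity in $\dot B^{-1}_{\infty,q}$ then holds exactly for $q\le2$, and the constant in the Koch-Tataru theorem is at most $\sqrt3$. Under the same hypothesis, blow-up also occurs for data whose first $n$ Picard iterates are small, for any $n$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The equation}

We study the system
$$
(NS)\qquad \left\{\begin{array}{l}\partial_t u-\Delta u+\PP\dv(u\otimes u)=0\\ u_{|t=0}=u_0\end{array}\right.
$$
on $\R^3$, for a real, divergence free datum $u_0$. The viscosity equals one and there is no force. The Leray projector $\PP$ has symbol $P(\xi)=I-\xi\otimes\xi/|\xi|^2$. In integral form the equation is
$$
u=e^{t\Delta}u_0-\cB(u,u),\qquad \cB(u,v)(t)=\int_0^t e^{(t-s)\Delta}\PP\dv(u\otimes v)(s)\,ds,
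$$
and its Picard iterates are
\begin{equation}\label{picard}
u^{(0)}=0,\qquad u^{(k)}=e^{t\Delta}u_0-\cB(u^{(k-1)},u^{(k-1)}).
\end{equation}

\subsection{Small data in critical spaces}

The iterates converge to a global smooth solution if $u_0$ is small in $\dot H^{1/2}$ (Fujita and Kato~\cite{FK}), in $L^3$ (Kato~\cite{K}), or in $BMO^{-1}$ (Koch and Tataru~\cite{KT}). The last space contains $\Bq$ for $q\le2$.

For $q>2$, Germain~\cite{G} showed that the second iterate is unbounded from $\Bq$ to $\mathcal S'$. Many high frequency waves, with amplitudes in $\ell^q\setminus\ell^2$, can all feed the same low frequency. Norm inflation was proved by Bourgain and Pavlovi\'c~\cite{BP} for $q=\infty$, by Yoneda~\cite{Y} for $q>2$, and by Wang~\cite{W} for $q\le 2$. Inverse cascades with many steps later gave non-uniqueness for a large datum in $BMO^{-1}$ (Coiculescu and Palasek~\cite{CP}), and arbitrarily large solutions issued from a bounded subset of $BMO^{-1}(\mathbb T^3)$ (Palasek~\cite{P}). See also~\cite{CLY} for uniqueness questions in $\Bq$.

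Norm inflation does not imply loss of regularity: it also occurs for $q\le2$, where small solutions are global. Two questions therefore remain. Does a smooth datum which is small in $\Bq$, $q>2$, give a global smooth solution? And how large can the constant in the Koch-Tataru theorem be? For a model equation, the failure of the small data theory in $\dot B^{-1}_{\infty,\infty}$ goes back to Montgomery-Smith~\cite{MS}.

\subsection{Singularities}

Blow-up with a smooth force was obtained by OpenAI~\cite{O}; see also Lei and Ren~\cite{LeiRen}, and~\cite{CCN} for the density of such forces. Without force, Alp\"oge and Buckmaster~\cite{AB} have announced a blow-up based on a backward discretely self-similar solution. According to the accounts in~\cite{CX,LeiRen}, this solution satisfies $|U(t,x)|\lesssim(|x|+\sqrt{-t})^{-1}$, and its existence rests on a numerical certificate which was still to be released. We therefore state its existence as a hypothesis.

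\medskip

\noindent\textbf{(H)} \emph{There exist $p\in(3,\infty)$, $\lambda>1$, $Q\in O(3)$ and a nonzero mild solution $U\in C((-\infty,0),L^p)$ such that}
$$
U(t,x)=\lambda^{-1}Q^{T}\,U(\lambda^{-2}t,\lambda^{-1}Qx).
$$

\medskip

A nonzero smooth discretely self-similar solution with the above pointwise bound satisfies (H) for every $p>3$, since distributional solutions in $C_tL^p$ are mild~\cite{FJR}. We assume nothing on the size of $U$ or on its stability.

We prove that under (H) the answer to the first question is no, and the constant in the second is at most $\sqrt3$, however large $U$ may be.

\section{Harmonic analysis background}

\subsection{Critical norms}

Let $\Delta_j=\psi(2^{-j}|D|)$ be a Littlewood-Paley decomposition, with $\psi\ge0$ supported in $[\frac34,\frac83]$. We set
\begin{gather*}
\|f\|_{\Bq}=\big\|\,2^{-j}\|\Delta_jf\|_\infty\big\|_{\ell^q(\mathbb Z)},\\
\|f\|_{BMO^{-1}}^2=\sup_{x,R}\ \frac1{|B(x,R)|}\int_0^{R^2}\!\!\int_{B(x,R)}|e^{t\Delta}f|^2\,dy\,dt .
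\end{gather*}
The second normalization is that of~\cite{KT}, and the number $\sqrt3$ refers to it. The subscript $\sigma$ indicates divergence free fields.

\subsection{The flow in $L^p$}

We fix $p\in(3,\infty)$; when (H) is assumed, $p$ is the exponent given there. We shall use the estimate
\begin{equation}\label{oseen}
\|e^{t\Delta}\PP\dv F\|_r\lesssim t^{-\frac12-\frac32(\frac1s-\frac1r)}\|F\|_s,\qquad 1\le s\le r\le\infty,
\end{equation}
and its classical consequences~\cite{FJR,LR}. Every $a\in L^p_\sigma$ has a unique maximal mild solution $\NS_t(a)$, $0\le t<T^*(a)$, which is smooth for $t>0$. If $T^*(a)$ is finite, the $L^p$ norm tends to infinity at that time. The set $\{(t,a):t<T^*(a)\}$ is open in $[0,\infty)\times L^p_\sigma$, and on this set $\NS_t(a)$ is continuous in $(t,a)$ and of class $C^1$ in $a$. For Schwartz data it is the classical finite energy solution.

\section{Main result}

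\begin{theorem}\label{main}
Let $2<q\le\infty$ and $\varepsilon>0$, and consider the conditions
\begin{equation}\label{small}
f\in C^\infty_{c,\sigma}(\R^3),\qquad \|f\|_{\Bq}\le\varepsilon,\qquad \|f\|_{BMO^{-1}}\le\sqrt3+\varepsilon .
\end{equation}

(i) Let $u_0,b\in L^p_\sigma$ and $0<\tau<T^*(b)$. There is an $f$ satisfying~\eqref{small} such that $T^*(u_0+f)>\tau$ and
$$
\|\NS_\tau(u_0+f)-\NS_\tau(b)\|_p\le\varepsilon .
$$

\medskip

(ii) Assume (H). Let $u_0\in L^p_\sigma$, $T>0$ and $x_0\in\R^3$. There is an $f$ satisfying~\eqref{small} such that $T^*(u_0+f)=T$. The corresponding solution $u$ is unbounded in every neighbourhood of $(T,x_0)$, and
\begin{equation}\label{asympt}
(T-t)^{\frac12-\frac3{2p}}\,\|u(t)-U(t-T,\cdot-x_0)\|_p\longrightarrow0\qquad\mbox{as }t\to T .
\end{equation}

\medskip

(iii) Assume (H). Let $n\ge1$ and $0<T\le T_1<\infty$. There is an $f\in C^\infty_{c,\sigma}$ with $\|f\|_{\Bq}\le\varepsilon$ and $T^*(f)=T$ whose Picard iterates satisfy
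$$
\sqrt t\,\|u^{(k)}(t)\|_\infty\le\varepsilon\qquad\mbox{for }1\le k\le n,\quad 0<t\le T_1 .
$$
\end{theorem}

Let us relate these statements to the questions of the introduction.

\begin{itemize}
\item Point $(i)$ is unconditional. Take $u_0=0$, $b$ large and $\tau$ small. It follows that no ball of $BMO^{-1}$ of radius greater than $\sqrt3$ carries an a priori bound for smooth solutions, even in $\mathcal S'$. Palasek~\cite{P} proved unbounded growth for some bounded set on the torus. Here the radius is explicit, the target is arbitrary, and the data are at the same time small in $\Bq$.

\item Point $(ii)$ with $u_0=0$, together with~\cite{KT}, shows that under (H) \emph{all sufficiently small smooth, compactly supported data in $\Bq$ give global smooth solutions if and only if $q\le2$}. For $q>2$ the blow-up data are dense in $C^\infty_{c,\sigma}$ for the $\Bq$ norm. In $BMO^{-1}$, every element of $C^\infty_{c,\sigma}$ is at distance at most $\sqrt3$ from them. We do not claim that $\sqrt3$ is optimal. Without assuming (H), point $(ii)$ says that a global regularity theorem in any of these balls would exclude discretely self-similar singularities of every size.

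\item Chemin and Gallagher~\cite{CG} proved global regularity when the source term of the second iterate is exponentially small in terms of $\|u_0\|_{\dot B^{-1}_{\infty,2}}$. Point $(iii)$ shows that under (H), smallness of finitely many iterates in the critical norm $\sup\sqrt t\,\|\cdot\|_\infty$ on a time interval does not by itself give regularity on that interval.
\end{itemize}

The proof uses the high-high to low interaction of~\cite{G,BP} to produce a prescribed field. Prescribing it through Nash's decomposition of positive matrices~\cite{N}, and iterating, is the method of~\cite{CP,P}. The main new step is Lemma~\ref{game}, which replaces the repeated squaring of~\cite{P} by a long sequence of very weak waves and yields the constant $\sqrt3$. Its formulation is reminiscent of the game of Kohn and Serfaty~\cite{KS} for motion by curvature. Finally, approximation alone does not give a singularity, since $U$ may be unstable. We approximate whole families of solutions and apply Brouwer's theorem, as is customary in blow-up constructions~\cite{MZ} and in control theory~\cite{AS}.

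\section{The second iterate of a wave packet}\label{secwave}

Let $h(\theta)=\sum_k h_ke^{ik\theta}$ be a real trigonometric polynomial with $h_0=0$, and let $m=\sum|h_k|^2$ be the mean of $h^2$. Let $\xi$ be a unit vector, and let $A\in C_c^\infty(\R^3,\R^3)$ satisfy $A\cdot\xi=0$. A \emph{wave packet of amplitude $A$} is a sequence of real, divergence free fields
$$
g_N(x)=N A(x)\,h'(N\xi\cdot x)+\sum_{k\,:\,h_k\ne0}r_{N,k}(x)e^{ikN\xi\cdot x},\qquad |\widehat{r_{N,k}}(\eta)|\le C\langle\eta\rangle^{-7},
$$
where $N$ runs over the powers of $2$. We need two examples. The first is
\begin{equation}\label{ex1}
g_N=\curl\big(\sin(N\xi\cdot x)\,A\times\xi\big),\qquad h=\sin,\quad m=\tfrac12,
\end{equation}
which is compactly supported. The second is
\begin{equation}\label{ex2}
g_N=\PP\dv\big(h(N\xi\cdot x)M\big),\qquad A=P(\xi)M\xi,
\end{equation}
where $M$ is a symmetric matrix field of class $C_c^\infty$. In this case the bound on $r_{N,k}$ holds because $\zeta\mapsto P(\zeta)\widehat M(\eta)\zeta$ is Lipschitz, with constant $C|\widehat M(\eta)|$.

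Write
$$
w=e^{t\Delta}g_N=w_0+w_1,\qquad w_0=NA(x)H(N^2t,N\xi\cdot x),\qquad H(s,\cdot)=e^{s\partial_\theta^2}h',
$$
and set
$$
d=\frac m2\,\PP\dv(A\otimes A).
$$
In this section, constants do not depend on $N$. For the examples~\eqref{ex1} and~\eqref{ex2}, all bounds and limits are uniform when $A$ or $M$ ranges over a bounded subset of $C_c^\infty$.

\begin{lemma}\label{second}
Let $2\le r\le\infty$ and $T_1<\infty$. Then
\begin{align}
\|w_1(t)\|_r&\lesssim e^{-N^2t/8}+N^{-2}(1+t)^{-\frac3{2r'}}&&\mbox{for }t\ge0,\label{w1}\\
\|\cB(w,w)(t)-e^{t\Delta}d\|_r&\lesssim(1+N^2t)^{-1/2}&&\mbox{for }0\le t\le T_1.\label{Bww}
\end{align}
\end{lemma}

\textsc{Proof:} At the frequency $\zeta=\eta+kN\xi$, the $k$-th term of $\widehat{w_1}$ equals
$$
ikNh_k\big(e^{-t|\zeta|^2}-e^{-tk^2N^2}\big)\widehat A(\eta)+e^{-t|\zeta|^2}\widehat{r_{N,k}}(\eta).
$$
For $|\eta|\le N/2$ this is $O(e^{-N^2t/8}\langle\eta\rangle^{-4})$, by the mean value theorem. For $|\eta|>N/2$ it is $O\big(N^{-2}\langle\eta\rangle^{-4}(e^{-t|\zeta|^2}+e^{-tN^2})\big)$. The Hausdorff-Young inequality gives~\eqref{w1}. The same splitting gives, for a Schwartz field $\phi$ and an integer $k\neq0$,
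\begin{equation}\label{osc}
\|e^{t\Delta}\PP(\phi\, e^{ikN\xi\cdot x})\|_r\lesssim e^{-N^2t/4}+N^{-2}.
\end{equation}

We turn to~\eqref{Bww}. By~\eqref{w1}, $\|w\otimes w-w_0\otimes w_0\|_r\lesssim Ne^{-N^2t/8}+N^{-1}$. Since
\begin{equation}\label{conv}
\int_0^t(t-s)^{-1/2}Ne^{-N^2s/8}\,ds\lesssim(1+N^2t)^{-1/2},
\end{equation}
estimate~\eqref{oseen} allows us to replace $w$ by $w_0$. Because $A\cdot\xi=0$, no derivative falls on the phase:
$$
\dv(w_0\otimes w_0)=N^2H^2(N^2t,N\xi\cdot x)\,\dv(A\otimes A).
$$
Expand $H^2(s,\theta)=\sum_k\rho_k(s)e^{ik\theta}$. The sum is finite and $|\rho_k(s)|\lesssim e^{-2s}$. By~\eqref{osc}, the terms $k\ne0$ contribute $O(e^{-N^2t/4}+N^{-2})$ to $\cB(w_0,w_0)$. Finally $\rho_0(s)=\sum k^2|h_k|^2e^{-2k^2s}$ has integral $m/2$ over $(0,\infty)$, so the term $k=0$ is
$$
\int_0^tN^2\rho_0(N^2s)\,e^{(t-s)\Delta}\PP\dv(A\otimes A)\,ds=e^{t\Delta}d+O(e^{-2N^2t}+N^{-2})
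$$
in $L^r$. $\blacksquare$

\medskip

Once the packet has been dissipated, the second iterate is its only trace in the full solution.

\begin{proposition}\label{kick}
There is a constant $c(h,p)>0$ with the following property. If $\|A\|_\infty\le c(h,p)$ and $t_N=1/N$, then $T^*(a+g_N)>t_N$ for large $N$, and
$$
\NS_{t_N}(a+g_N)\longrightarrow a-d\qquad\mbox{in }L^p,
$$
uniformly for $a$ in compact subsets of $L^p_\sigma$.
\end{proposition}

\textsc{Proof:} Write the solution as $w+v$, so that
\begin{equation}\label{eqv}
v=e^{t\Delta}a-\cB(w,w)-\cB(w,v)-\cB(v,w)-\cB(v,v).
\end{equation}
Let $y(t)=\sup_{s\le t}\|v(s)\|_p$. By~\eqref{w1}, $\|w(t)\|_\infty\le C_h\|A\|_\infty Ne^{-N^2t}+C$. Hence~\eqref{oseen} and~\eqref{conv} give
\begin{equation}\label{cross}
\begin{split}
\|\cB(w,v)(t)\|_p+\|\cB(v,w)(t)\|_p&\le\Big(\frac{C_{h,p}\|A\|_\infty}{(1+N^2t)^{1/2}}+C\sqrt t\Big)y(t),\\
\|\cB(v,v)(t)\|_p&\le Ct^{\frac12-\frac3{2p}}y(t)^2 .
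\end{split}
\end{equation}
Choose $c(h,p)=1/(4C_{h,p})$. Using~\eqref{Bww}, we find for large $N$, as long as $t\le t_N$ and the solution exists,
$$
y(t)\le C_1+\tfrac12y(t)+Ct_N^{\frac12-\frac3{2p}}y(t)^2,\qquad y(0)\le C_1 .
$$
By continuity $y\le4C_1$, so the solution exists beyond $t_N$. At $t=t_N$ both right-hand sides in~\eqref{cross} tend to $0$. Moreover $w(t_N)\to0$ and $\cB(w,w)(t_N)\to d$ in $L^p$, by Lemma~\ref{second}. We conclude from~\eqref{eqv}. $\blacksquare$

\section{Proof of $(i)$ in Theorem~\ref{main}}

\subsection{Reduction of the problem}

For later use we prove a version with parameters. Let $K$ be a closed ball of a finite dimensional space, possibly a point. A \emph{family} is a continuous map $K\to L^p_\sigma$. Fix $\tau>0$, $\kappa>0$ and a family $b^*$. We say that a family $a$ is \emph{good} if
$$
T^*(a(z))>\tau\quad\mbox{and}\quad\|\NS_\tau(a(z))-b^*(z)\|_p<\kappa\qquad\mbox{for all }z\in K .
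$$

\begin{proposition}\label{reach}
If a good family exists, then for all $u_0\in L^p_\sigma$, $q>2$ and $\varepsilon>0$ there is a good family $u_0+f$ such that every $f(z)$ satisfies~\eqref{small}.
\end{proposition}

Point $(i)$ is the case where $K$ is a point, $b^*=\NS_\tau(b)$ and $\kappa=\varepsilon$.

From now on amplitudes and matrix fields are smooth in $(z,x)\in K\times\R^3$ and compactly supported, and we omit $z$. Since $K$ is compact and the flow is jointly continuous, good families form an open set for uniform convergence. For the same reason, if $t_N\to0$ and $\NS_{t_N}(a_N)$ converges uniformly to a good family, then $a_N$ is good for large $N$. Proposition~\ref{kick} thus gives the following rule.

\medskip

\noindent\textbf{Replacement rule.} \emph{Let $g_N$ be as in~\eqref{ex1} or~\eqref{ex2}, with $\|A\|_\infty\le c(h,p)$. If $a-\frac m2\PP\dv(A\otimes A)$ is good, then so is $a+g_N$ for all large $N$.}

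\medskip

Let $\Sym$ be the space of traceless symmetric matrices with the Frobenius norm, and let $M^\circ$ denote the traceless part of $M$. Note that $\PP\dv M^\circ=\PP\dv M$.

\begin{lemma}\label{dense}
Every family is a uniform limit of families $-\PP\dv S$ with $S\in C_c^\infty(K\times\R^3,\Sym)$.
\end{lemma}

\textsc{Proof:} The fields $\Delta\phi=\PP\dv(\nabla\phi+\nabla\phi^T)$, $\phi\in C^\infty_{c,\sigma}$, are dense in $L^p_\sigma$. Indeed, if $g\in L^{p'}_\sigma$ annihilates them, then $\Delta\curl g=0$, so $\widehat g$ is supported at the origin and $g=0$. It remains to use a partition of unity on $K$. $\blacksquare$

\medskip

We thus start from a good family $u_0-\PP\dv S$, where the stress $S$ may be very large. Write $-\mu(S)$ for the lowest eigenvalue of $S\in\Sym$. In Subsection~\ref{convert} we trade $S$ for a datum whose squared $BMO^{-1}$ norm is about $3\sup\mu(S)$. Our first task is therefore to bring $\mu(S)$ down to about $1$.

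\subsection{An algebraic lemma}

The replacement rule lets us subtract $\frac m2A\otimes A$ from the stress, at the cost of adding an oscillation whose sign we do not control. We look for a function of $S$ which decreases whatever that sign is.

\begin{lemma}\label{game}
Let $\mu_*>1$ and let $\Omega\subset\Sym$ be compact. There exist $h$ as in Section~\ref{secwave} with $|h|\le1$, unit vectors $\xi_1,\dots,\xi_I$, and maps $M_i\in C_c^\infty(\Sym\setminus\{0\},\Sym)$ with the following property. Set $A_i(S)=P(\xi_i)M_i(S)\xi_i$ and
$$
\Theta_i(S,y)=S+\beta y\,M_i(S)-\frac m2\beta^2\big(A_i(S)\otimes A_i(S)\big)^\circ .
$$
For every sufficiently small $\beta>0$, a fixed finite number of cycles $\Theta_1,\dots,\Theta_I$ takes $\Omega$ into $\{\mu<\mu_*\}$, whichever value $y\in[-1,1]$ is used at each move.
\end{lemma}

\textsc{Proof:} \emph{Step 1: the function.} Let $s=|S|/\sqrt6$, and let $\ell$ be the largest eigenvalue of $S$. The characteristic polynomial of $S$ is $X^3-3s^2X-\det S$. Hence $\det S=3s^2\mu-\mu^3$, and for some $\vartheta\in[0,\pi/3]$,
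$$
\ell=2s\cos\vartheta,\qquad\mu=2s\cos(\pi/3-\vartheta).
$$
In particular $s\le\mu$, $s\le\ell\le2s$, and $\ell/s\to2$ when $\mu/s\to1$. For $\delta>0$ define
\begin{equation}\label{Phi}
\Phi(S)=2(1+\delta)s^3-\det S=2\delta s^3+(\mu-s)^2(\mu+2s).
\end{equation}
This function is homogeneous of degree $3$, and it is smooth and positive away from $0$. Its gradient in $\Sym$ is
$$
\nabla\Phi=(1+\delta)sS-S^2+2s^2I,
$$
which does not vanish for $S\neq0$, by homogeneity.

\emph{Step 2: one move.} Let $S\ne0$. Let $e_1,e_2$ be orthonormal eigenvectors for its largest and middle eigenvalues, and take
$$
\xi=e_2,\qquad M=e_1\otimes e_2+e_2\otimes e_1,\qquad A=P(\xi)M\xi=e_1 .
$$
Replacing $S$ by $S+yM$ increases $s^2$ by $y^2/3$ and the determinant by $\mu y^2$. Therefore
$$
\nabla\Phi:M=0,\qquad \tfrac12\nabla^2\Phi(M,M)=(1+\delta)s-\mu\le\delta s .
$$
On the other hand,
$$
\nabla\Phi:(A\otimes A)=\delta s\ell+(2s-\ell)(s+\ell)\ge\delta s\ell>0 .
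$$
It follows that
\begin{equation}\label{gain}
\max\big(0,\tfrac12\nabla^2\Phi(M,M)\big)<\frac m2\,\nabla\Phi:(A\otimes A),
\end{equation}
unless
\begin{equation}\label{fail}
\mu<(1+\delta)s\quad\mbox{and}\quad\ell\le2/m .
\end{equation}

\emph{Step 3: the constants.} Fix $\sigma\in(1,\mu_*)$. Let $h$ be a Fej\'er mean of $\operatorname{sgn}(\sin\theta)$, of order so high that $m>1/\sigma$. Under~\eqref{fail} we have $s\le1/m+o(1)$ as $\delta\to0$, and~\eqref{Phi} gives $\Phi\le\delta s^3(2+3\delta+\delta^2)$. So for small $\delta$, condition~\eqref{fail} implies $\Phi<c_0$, where $c_0=2\delta\sigma^3$.

Conversely, if $\Phi\le c_0$, then~\eqref{Phi} gives $s\le\sigma$ and $(\mu-s)^3\le c_0$. Hence $\mu\le\sigma(1+(2\delta)^{1/3})<\mu_*$ for small $\delta$. Fix $\delta$ accordingly. By compactness, $\mu<\mu_*$ on $\{\Phi\le c_0'\}$ for some $c_0'>c_0$. Take $c_1\ge c_0'$ with $\Omega\subset\{\Phi\le c_1\}$.

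\emph{Step 4: iteration.} At each point of the compact set $\Sigma=\{c_0\le\Phi\le c_1\}$, Step 2 provides $\xi$ and $M$ satisfying~\eqref{gain}. For nearby $S$, keep $\xi$ and replace $M$ by its orthogonal projection on $\nabla\Phi(S)^\perp$. This projection is smooth in $S$, and~\eqref{gain} persists by continuity. Cover $\Sigma$ by finitely many such neighbourhoods. Choose cut-off functions $\chi_i$ supported in them, with $\sum\chi_i^2\ge1$ on $\Sigma$, and let $M_i$ be $\chi_i$ times the projected matrix.

Since $\nabla\Phi:M_i=0$, Taylor's formula and~\eqref{gain} give
$$
\Phi(\Theta_i(S,y))\le\Phi(S)-c\beta^2\chi_i(S)^2+C\beta^3\qquad\mbox{for all }S\in\Sym,\ |y|\le1,
$$
with $c>0$. A move displaces $S$ by $O(\beta)$. So a full cycle takes $S$ to a matrix $S'$ with
$$
\Phi(S')\le\Phi(S)-c\beta^2\sum_i\chi_i(S)^2+C'\beta^3 .
$$
If $\beta$ is small and $\Phi(S)\le c_1$, this yields $\Phi(S')\le\max(\Phi(S)-c\beta^2/2,\,c_0')$. After $\lceil2c_1/(c\beta^2)\rceil$ cycles we have $\Phi\le c_0'$. $\blacksquare$

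\subsection{Lowering the stress}

Let $u_0-\PP\dv S$ be good and let $\mu_*>1$. Apply Lemma~\ref{game} to the range of $S$, with $\beta$ so small that $\beta\|A_i\|_\infty\le c(h,p)$ for all $i$. Consider
$$
S'(x)=\Theta_i\big(S(x),h(N\xi_i\cdot x)\big).
$$
This field is smooth, and it is compactly supported because $M_i(0)=0$. With $A=-\beta A_i(S)$,
$$
u_0-\PP\dv S'=\Big(u_0-\PP\dv S+\frac m2\PP\dv(A\otimes A)\Big)+g_N,
$$
where $g_N$ is the packet~\eqref{ex2} associated with $M=-\beta M_i(S)$, whose amplitude is $A$. By the replacement rule, $u_0-\PP\dv S'$ is good for large $N$.

Fix such an $N$, and apply the next move to $S'$ with a new, larger frequency. After the finitely many moves of Lemma~\ref{game} we obtain a good family, still denoted $u_0-\PP\dv S$, such that
\begin{equation}\label{low}
\mu(S)<\mu_*\qquad\mbox{on }K\times\R^3 .
\end{equation}

\subsection{From the stress to a small datum}\label{convert}

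By~\eqref{low}, $S+\mu_*I$ ranges over a compact set of positive definite matrices. On such a set one has Nash's decomposition~\cite{N}
$$
G=\sum_{l=1}^L c_l(G)^2\,e_l\otimes e_l,
$$
with fixed unit vectors $e_l$ and smooth functions $c_l$. Indeed, near a given positive definite matrix one can use a basis of six rank one projectors in which the coordinates are positive, and these local formulas are patched by a partition of unity made of squares.

Let $\varphi\in C_c^\infty$, with $0\le\varphi\le1$ and $\varphi=1$ on the support of $S$. Given a large integer $J$, we now denote by $A_1,\dots,A_{JL}$ the fields $2J^{-1/2}\varphi\,c_l(S+\mu_*I)\,e_l$, each repeated $J$ times. Then
\begin{equation}\label{nash}
\frac14\sum_jA_j\otimes A_j=S+\mu_*\varphi^2I,\qquad\frac14\sum_j|A_j|^2\le3\mu_*,\qquad|A_j|^2\le\frac{12\mu_*}J .
\end{equation}
Our good family is thus $u_0-\sum_jd_j$, where $d_j=\frac14\PP\dv(A_j\otimes A_j)$.

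Each $A_j$ has a constant direction, so there is a unit vector $\xi_j$ orthogonal to it. Let $g_j$ be the packet~\eqref{ex1} with amplitude $A_j$ and frequency $N_j$. For large $J$, the replacement rule lets us exchange $-d_j$ for $g_j$, one index after the other. We obtain a good family
$$
u_0+f,\qquad f=\sum_{j=1}^{JL}g_j\in C^\infty_{c,\sigma}.
$$
At each step $N_j$ may be taken as large as we like. We require $N_1\ge\Lambda^2$ and $N_{j+1}\ge\Lambda^2N_j$, with $\Lambda$ large. Below, $o(1)$ refers to $\Lambda\to\infty$ with the $A_j$ fixed.

\subsection{The norm in $\Bq$}

Write $g_j=\curl\Psi_j$ as in~\eqref{ex1}. By Bernstein's inequality,
$$
2^{-k}\|\Delta_kg_j\|_\infty\lesssim\|\Delta_k\Psi_j\|_\infty\lesssim\|A_j\|_\infty,
$$
with absolute constants. Moreover
$$
\sum_{|k-\log_2N_j|>2}\|\Delta_k\Psi_j\|_\infty\lesssim\int_{|\eta|\ge N_j/2}|\widehat{A_j}(\eta)|\,d\eta=o(1).
$$
For large $\Lambda$, the remaining groups of five indices $k$ are disjoint. Hence
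\begin{equation}\label{besov}
\|f\|_{\Bq}\le C\mu_*^{1/2}L^{1/q}J^{\frac1q-\frac12}+o(1).
\end{equation}

\subsection{The norm in $BMO^{-1}$}

By~\eqref{w1}, $e^{t\Delta}f$ differs from
$$
W=\sum_jN_je^{-N_j^2t}A_j(x)\cos(N_j\xi_j\cdot x)
$$
by $o(1)$ in $L^2((0,\infty),L^\infty)$, so it suffices to estimate $W$. The time integral of a cross term $j<j'$ in $|W|^2$ is $O(N_j/N_{j'})$. Thus, uniformly in $x$ and $R$,
$$
\int_0^{R^2}|W|^2\,dt\le\frac12\sum_j\big(1-e^{-2N_j^2R^2}\big)|A_j|^2\cos^2(N_j\xi_j\cdot x)+o(1).
$$
Average this over a ball of radius $R$, and distinguish three kinds of indices.

If $N_jR\le1/\Lambda$, the $j$-th term is $o(1)$. If $N_jR\ge\Lambda$, an integration by parts shows that the average of $|A_j|^2\cos(2N_j\xi_j\cdot x)$ is $O((N_jR)^{-1}+N_j^{-1})$. The $j$-th term then contributes at most the average of $\frac14|A_j|^2$, plus $o(1)$. At most one index remains, and it contributes at most $\frac12\|A_j\|_\infty^2$. By~\eqref{nash},
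\begin{equation}\label{bmo}
\|f\|_{BMO^{-1}}^2\le3\mu_*+\frac{6\mu_*}J+o(1).
\end{equation}
Choose $\mu_*$ close to $1$, then $J$ large, then $\Lambda$ large. Since $q>2$, estimates~\eqref{besov} and~\eqref{bmo} give~\eqref{small}. This proves Proposition~\ref{reach} and point $(i)$. $\blacksquare$

\section{Proof of $(ii)$ in Theorem~\ref{main}}

\subsection{Reduction of the problem}

By translation we may take $x_0=0$. Set
$$
Dv(x)=\lambda^{-1}Q^Tv(\lambda^{-1}Qx),\qquad\tau=(1-\lambda^{-2})T,\qquad\cR=D\circ\NS_\tau,\qquad V=U(-T).
$$
Then $\|Dv\|_p=\theta_0\|v\|_p$, where $\theta_0=\lambda^{3/p-1}<1$. By (H), $\cR V=V$. Also $V\ne0$, since otherwise $U$ would vanish for $t\ge-T$, and then everywhere by self-similarity. The symmetries of $(NS)$ give $\NS_t\circ D=D\circ\NS_{\lambda^{-2}t}$, whence
$$
\cR^n=D^n\circ\NS_{\tau_n},\qquad\tau_n=(1-\lambda^{-2n})T .
$$

Suppose that $\cR^na$ is defined for all $n$ and tends to $V$. Then $u(t)=\NS_t(a)$ exists on $[0,T)$, and
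$$
D^nu(\tau_n+\lambda^{-2n}s)=\NS_s(\cR^na)\longrightarrow U(s-T)\quad\mbox{in }L^p,
$$
uniformly for $s\in[0,\tau]$. This is~\eqref{asympt}. If $u$ were bounded near $(T,0)$, then $D^nu(\tau_n)$ would tend to $0$ locally uniformly, contradicting $V\ne0$. So $u$ is singular at $(T,0)$ and $T^*(a)=T$.

By Proposition~\ref{reach}, point $(ii)$ is now a consequence of the following statement.

\begin{proposition}\label{robust}
One can choose $K$, $b^*$ and $\kappa$ so that good families exist, and so that every good family has a member $a(z)$ with $\cR^na(z)\to V$.
\end{proposition}

\subsection{The linearized map}

Let $\mathcal L=\cR'(V)$. We claim that $\mathcal L-De^{\tau\Delta}$ is compact on $L^p_\sigma$.

Let $\bar U(t)=U(t-T)$, and define $\mathcal Kv=\cB(\bar U,v)+\cB(v,\bar U)$ on $C([0,\tau],L^p_\sigma)$. By~\eqref{oseen},
\begin{equation}\label{volterra}
\|\mathcal Kv(t)\|_p\lesssim\int_0^t(t-s)^{-\frac12-\frac3{2p}}\,\big\|\,|\bar U(s)|\,|v(s)|\,\big\|_{p/2}\,ds .
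\end{equation}
Thus $\mathcal K$ is a Volterra operator with an integrable singularity, and $I+\mathcal K$ is invertible. The linearized solution with datum $v_0$ is
$$
(I+\mathcal K)^{-1}e^{t\Delta}v_0=e^{t\Delta}v_0-(I+\mathcal K)^{-1}\mathcal Ke^{t\Delta}v_0 .
$$
Let $v_0^n\rightharpoonup0$ in $L^p_\sigma$. For each $s>0$, $e^{s\Delta}v_0^n$ is bounded in $L^p$ and tends to $0$ locally uniformly. Since $\bar U(s)\in L^p$, the norm $\|\,|\bar U(s)|\,|e^{s\Delta}v_0^n|\,\|_{p/2}$ tends to $0$, and it is bounded in $n$ and $s$. It therefore tends to $0$ in $L^r(0,\tau)$ for every finite $r$. By~\eqref{volterra} and H\"older's inequality, $\mathcal Ke^{t\Delta}v^n_0\to0$ in $C([0,\tau],L^p)$. As $L^p_\sigma$ is reflexive, the claim follows.

Since $\|De^{\tau\Delta}\|\le\theta_0$, the spectrum of $\mathcal L$ outside the closed disc of radius $\theta_0$ consists of isolated eigenvalues of finite multiplicity. Pick $\theta\in(\theta_0,1)$ such that the circle of radius $\theta$ avoids them. We obtain an invariant splitting $L^p_\sigma=E\oplus Y$, with projections $\pi_E$ and $\pi_Y$, such that $\dim E<\infty$ and
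$$
\|\mathcal L^n|_Y\|\lesssim\theta_-^n,\qquad\|(\mathcal L|_E)^{-n}\|\lesssim\theta_+^{-n},\qquad\theta_-<\theta<\theta_+ .
$$

\subsection{The stable manifold}

The map $G(v)=\cR(V+v)-V-\mathcal Lv$ vanishes at $0$, and its Lipschitz constant on small balls around $0$ is as small as we wish. For small $y\in Y$, the contraction principle in the norm $\sup_n\theta^{-n}\|v_n\|_p$ therefore solves
$$
v_n=\mathcal L^ny+\sum_{0\le j<n}\mathcal L^{n-1-j}\pi_YG(v_j)-\sum_{j\ge n}(\mathcal L|_E)^{n-1-j}\pi_EG(v_j),\qquad n\ge0 .
$$
The solution is Lipschitz in $y$ and satisfies $V+v_{n+1}=\cR(V+v_n)$. Setting $\Gamma(y)=\pi_Ev_0$, we get a Lipschitz map $\Gamma$ from a neighbourhood of $0$ in $Y$ to $E$, with $\Gamma(0)=0$ and
\begin{equation}\label{stable}
\cR^n\big(V+y+\Gamma(y)\big)\longrightarrow V .
\end{equation}

\subsection{Proof of Proposition~\ref{robust}}

For small $e\in L^p_\sigma$ we have $\|\Gamma(\pi_Ye)-\pi_Ee\|_p\le C_2\|e\|_p$, with $C_2\geq1$. For small $\rho>0$ take
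$$
K=\{z\in E:\|z\|_p\le\rho\},\qquad b^*(z)=D^{-1}(V+z),\qquad\kappa=\frac{\rho}{C_2\theta_0}.
$$
A family $a$ is then good exactly when $\cR a(z)$ is defined and
$$
\cR a(z)=V+z+e(z),\qquad\|e(z)\|_p<\rho/C_2,\qquad\mbox{for all }z\in K.
$$
The family $a(z)=V+(\mathcal L|_E)^{-1}z$ has $e=o(\rho)$, so it is good if $\rho$ is small enough.

Given any good family, the map $z\mapsto\Gamma(\pi_Ye(z))-\pi_Ee(z)$ is continuous from $K$ to $K$. By Brouwer's theorem it has a fixed point $z$. With $y=\pi_Ye(z)$, this means that $\cR a(z)=V+y+\Gamma(y)$. By~\eqref{stable}, $\cR^na(z)\to V$. This proves Proposition~\ref{robust} and point $(ii)$. $\blacksquare$

\section{Proof of $(iii)$ in Theorem~\ref{main}}

\subsection{Idea of the proof}

The field produced by the packets of Subsection~\ref{convert} is absent from the first iterate and appears in the second. That construction therefore delays the Picard scheme by one step, and we shall apply it $n$ times.

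Set $[u]_\gamma=\sup_{0<t\le T_1}t^\gamma\|u(t)\|_\infty$. By~\eqref{oseen},
\begin{equation}\label{bil}
[\cB(u,v)]_\gamma\lesssim[u]_\alpha[v]_{\alpha'}\qquad\mbox{if }\alpha+\alpha'\le\gamma+\tfrac12<1 .
\end{equation}
To follow the delay, we allow a different datum at each step. For $a_1,\dots,a_n\in L^p_\sigma$ let
$$
u^0=0,\qquad u^k=e^{t\Delta}a_k-\cB(u^{k-1},u^{k-1}),\qquad\cN(a_1,\dots,a_n)=\max_{k\le n}\,[u^k]_{1/2}.
$$
When all the $a_k$ are equal, these are the iterates~\eqref{picard}. Let $\gamma_0=\frac3{2p}<\frac12$. Since $[e^{t\Delta}a]_{\gamma_0}\lesssim\|a\|_p$, estimate~\eqref{bil} shows that the $u^k$ depend continuously on the data in the norm $[\,\cdot\,]_{\gamma_0}$. In particular $\cN$ is continuous. Clearly
\begin{equation}\label{delay}
\cN(0,a_2,\dots,a_n)=\cN(a_2,\dots,a_n).
\end{equation}

\subsection{The effect of one packet}

\begin{lemma}\label{iter}
Let $g_N$ be the packet~\eqref{ex1} and $d=\frac14\PP\dv(A\otimes A)$. As $N\to\infty$,
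$$
\cN(a_1+g_N,\dots,a_n+g_N)\le\max\big(\cN(a_1,a_2-d,\dots,a_n-d),\,\|A\|_\infty\big)+o(1),
$$
uniformly for $a_k$ bounded in $L^p_\sigma$ and $A$ bounded in $C_c^\infty$.
\end{lemma}

\textsc{Proof:} Let $w=e^{t\Delta}g_N$. Denote by $w+v^k$ the iterates on the left, and by $\bar u^k$ those on the right. Fix $\gamma\in(\gamma_0,\frac12)$. We show by induction that $[v^k-\bar u^k]_\gamma\to0$. We have $v^1=\bar u^1$, and for $k\ge1$,
\begin{equation*}
\begin{split}
v^{k+1}-\bar u^{k+1}={}&\big(e^{t\Delta}d-\cB(w,w)\big)+\big(\cB(\bar u^k,\bar u^k)-\cB(v^k,v^k)\big)\\
&-\cB(w,v^k)-\cB(v^k,w).
\end{split}
\end{equation*}
The first bracket has norm $O(N^{-2\gamma})$ by~\eqref{Bww}. The second tends to $0$ by~\eqref{bil} and the induction hypothesis. The last two terms are bounded by
$$
C[w]_{1/2}\,[v^k-\bar u^k]_\gamma+C[w]_{1/2+\gamma-\gamma_0}\,[\bar u^k]_{\gamma_0}.
$$
This tends to $0$, because~\eqref{w1} gives $[w]_{1/2}\le\|A\|_\infty+o(1)$, and $[w]_\alpha\to0$ for $\alpha>\frac12$. The induction is complete.

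For $t\le1/N$ we deduce $\sqrt t\,\|v^k(t)\|_\infty=o(1)$, so only $w$ contributes to $[w+v^k]_{1/2}$. For $t\ge1/N$ we have $\sqrt t\,\|w(t)\|_\infty=o(1)$, so only $\bar u^k$ contributes. $\blacksquare$

\subsection{Conclusion}

Take $K$, $b^*$ and $\kappa$ from Proposition~\ref{robust}. We prove by induction on $n\geq1$ that there is a good family $f$, with values in $C^\infty_{c,\sigma}$, such that
\begin{equation}\label{ind}
\|f\|_{\Bq}\le\varepsilon\qquad\mbox{and}\qquad\cN(\underbrace{f,\dots,f}_{n})<\varepsilon\qquad\mbox{on }K.
\end{equation}
Start from the family obtained at rank $n-1$, or from any good family if $n=1$. By Lemma~\ref{dense}, the continuity of $\cN$ and~\eqref{delay}, there is a good family $a=-\PP\dv S$ such that $\cN(0,a,\dots,a)<\varepsilon$, with $n$ entries.

Run the construction of Subsection~\ref{convert} with $u_0=0$ and any $\mu_*>\sup\mu(S)$. Take $J$ so large that, in addition, $\|A_j\|_\infty<\varepsilon$. Then $a=-\sum d_j$. Set
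$$
f_j=\sum_{i\le j}g_i,\qquad b_j=f_j-\sum_{i>j}d_i .
$$
We have $\cN(f_0,b_0,\dots,b_0)<\varepsilon$. Apply Lemma~\ref{iter} with $a_1=f_{j-1}$ and $a_k=b_{j-1}+d_j$ for $k\ge2$. It shows that the inequality $\cN(f_j,b_j,\dots,b_j)<\varepsilon$ is preserved at step $j$ if $N_j$ is large enough. At the last step $f_j=b_j=f$. This family is good, and by~\eqref{besov} it satisfies~\eqref{ind} for large $J$ and $\Lambda$.

By Proposition~\ref{robust}, one member of this family blows up at time $T$. $\blacksquare$

\end{document}
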